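\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Load}{\mathsf{Load}}

\title{Near-Optimal Order Selection Prophet Inequalities\\ via Poisson Quotas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the order selection prophet inequality, an algorithm chooses the order in which it inspects $n$ independent values, and it may keep one of them. The i.i.d.\ case rules out any ratio above the Hill--Kertz constant $\beta\approx0.7454$. Can $\beta$ be attained for arbitrary distributions? The best guarantee we know of is $0.7258$.

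We give a $0.74$-approximation, which closes more than $70\%$ of the gap. We also show that the optimal ratio is \emph{exactly} $\beta$ if the algorithm may add one independent copy of one of the values. Both results come from contention resolution schemes in which every element spends its acceptance probability on the timetable of a Poisson process. Whether $\beta$ can be reached without the extra copy remains open.
\end{abstract}

\section{Introduction}

How much an online algorithm loses against a prophet depends on who controls the arrival order. Lee and Singla~\cite{LS18} settled two cases for the \emph{ex-ante} benchmark, on every matroid: the optimal ratio is $1/2$ when an adversary fixes the order, and $1-1/e$ when the order is random. They also showed that these value guarantees are equivalent to element-by-element guarantees, called online contention resolution schemes.

In many applications, sequential posted pricing among them, it is the algorithm that picks the order. Against the ex-ante benchmark this is of no help, because the tight example for $1-1/e$ consists of identical elements. Against the prophet it leads to a problem that goes back to Hill~\cite{Hill83}, and whose answer is unknown even when a single element is selected.

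\begin{defn}[Order selection prophet inequality]
Elements $i\in[n]$ have independent values $v_i\ge0$ with known distributions and finite means. The algorithm chooses an order and sees the values in this order. After each value it either selects it and stops, or discards it for good. It is a \emph{$c$-approximation} if the expected selected value is at least $c\cdot\E[\max_iv_i]$.
\end{defn}

For i.i.d.\ values the order is irrelevant, and the optimal ratio is the Hill--Kertz constant $\beta\approx0.7454$~\cite{HK82,Kertz86,CFHOV17}. This is the solution $\Gamma=\beta$ of
\begin{equation}\label{eq:kertz}
\int_0^1\frac{\Gamma\,dy}{1-\Gamma+\Gamma y(1-\ln y)}=1 .
\end{equation}
The main open question is whether the i.i.d.\ case is the worst one. Peng and Tang~\cite{PT22} obtained the ratio $0.7251$ for arbitrary distributions, and Bubna and Chiplunkar~\cite{BC23} improved it to $0.7258$.

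We come much closer to $\beta$ by making every instance imitate the i.i.d.\ one:
\begin{quote}
\emph{Any element can deliver its share of the prophet's value while blocking the others exactly as a Poisson process would. It only has to be inspected slightly more often.}
\end{quote}
The excess inspections can be supplied by one extra copy, and this gives exactly $\beta$. They can also be removed by rescheduling, and this gives $0.74$.

The model is in \S\ref{sec:model}, the results and techniques are in \S\ref{sec:results}, and other related work is in \S\ref{sec:related}.

\subsection{Model}\label{sec:model}

We assume that the distribution functions $F_i$ are continuous. This loses nothing. The algorithm can add independent noise from $[0,\epsilon]$ to each value at a cost of at most $\epsilon$, and since there are finitely many orders we can let $\epsilon\to0$. Define
\[ Y_i:=\prod_{j\ne i}F_j(v_i). \]
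This is the probability, given $v_i$, that the prophet selects $i$. In the spirit of contention resolution, we ask for a guarantee that holds for each element and each of its values.

\begin{defn}[Selectable scheme]
An order selection algorithm is \emph{$\Gamma$-selectable} if for every $i$, almost surely, $\Pr[\text{$i$ is selected}\mid v_i]\ge\Gamma\cdot Y_i$.
\end{defn}

Since $\sum_i\E[v_iY_i]=\E[\max_iv_i]$, a $\Gamma$-selectable scheme is a $\Gamma$-approximation.

\paragraph*{Example: Many identical elements}
The following informal calculation explains \eqref{eq:kertz}; the proofs do not use it. Suppose the values are i.i.d.\ and $n$ is large, so that the number of elements with $Y_i>y$ is roughly Poisson with mean $\ln(1/y)$. Lower a threshold $y$ from $1$ to $0$, and accept an inspected element if $Y_i>y$. For $\Gamma$-selectability it suffices to reach each element with a threshold in $[y,y+dy]$ with probability $\Gamma\,dy$. Then the algorithm is still running at threshold $y$ with probability
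\[ 1-\Gamma\int_y^1\ln(1/s)\,ds=1-\Gamma+\Gamma y(1-\ln y). \]
Each element must therefore be scheduled at threshold $y$ with the probability given by the integrand of \eqref{eq:kertz}. An element can be scheduled only once, so this is possible exactly when $\Gamma\le\beta$.

\subsection{Results and Techniques}\label{sec:results}

Our main theorem holds for arbitrary independent distributions.

\begin{theorem}\label{thm:main}
Every instance has a $0.74$-selectable scheme. In particular, there is a $0.74$-approximation order selection prophet inequality.
\end{theorem}

The scheme draws its order and all its thresholds before seeing any value. The standard reduction from threshold rules to posted prices~\cite{CHMS10,CFPV19} then gives the following.

\begin{corollary}
For one item and independent buyers, a sequential posted price mechanism that chooses the order of the buyers earns at least $0.74$ times the optimal auction revenue.
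\end{corollary}

Theorem~\ref{thm:main} falls short of $\beta$ by less than $0.0055$. We do not close this gap, but we show that a single extra draw does.

\begin{theorem}\label{thm:extra}
Suppose the algorithm may add to the instance one independent copy of an element of its choice. Then it can obtain $\beta\cdot\E[\max_{i\in[n]}v_i]$, and it needs the copy with probability less than $0.37$. No constant larger than $\beta$ is possible.
\end{theorem}

The proof of Theorem~\ref{thm:extra} is symbolic. The proof of Theorem~\ref{thm:main} also uses a few numerical bounds on explicit functions of one variable. These are collected in Claim~\ref{clm:num} and evaluated in \S\ref{sec:num}.

\paragraph*{Optimality of $\beta$ with an extra copy}
For an i.i.d.\ distribution, let $W_n$ be the optimal online value with $n$ draws. The increments $W_{n+1}-W_n=\E(v-W_n)^+$ are nonincreasing and $W_0=0$, so $W_{n+1}\le(1+1/n)W_n$. For every $\epsilon>0$ and all large $n$, some distribution has $W_n\le(\beta+\epsilon)\E[\max_{i\le n}v_i]$~\cite{HK82,Kertz86}. This proves the last sentence of Theorem~\ref{thm:extra}.

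\paragraph*{Our techniques}
We build on the arrival time design of Peng and Tang~\cite{PT22}. Each element independently draws an arrival time, from a density chosen so that it receives a $\Gamma$ fraction of its share of the prophet's value. The difficulty is that this density may have total mass above one. We call this mass the \emph{load} of the element. Peng and Tang use a value threshold that is common to all elements. An element then makes no progress while the threshold sweeps through values that only it can take, and in the meantime it is blocked by the others.

We give each element its own threshold. The threshold is determined by a \emph{quota}, which prescribes how likely the element is to have been selected by each time. In \S\ref{sec:quotas} we show that any quotas of load at most one yield a scheme.

In \S\ref{sec:poisson} we give each element the quota it would use if it were split into infinitely many small independent pieces. The probability that the algorithm is still running then follows the curve of the example above, \emph{whatever the instance is}. The key inequality, Lemma~\ref{lem:dom}, bounds how far the real element lags behind its split version. At $\Gamma=\beta$ the resulting overloads of all the elements sum to less than one, so one extra copy can absorb them.

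Without the copy, the load of an element is bounded by a concave quadratic expression, and this already gives $0.737$. An element has a large load only if its values are rarely among the highest. Such an element can start early while blocking very little, and there are only a few such elements. Letting them do so gives $0.74$.

\subsection{Further Related Work}\label{sec:related}

Krengel and Sucheston~\cite{KS77} proved the tight ratio $1/2$ for a fixed order. For order selection, the ratio $1-1/e$ follows from~\cite{CHMS10}, and Yan~\cite{Yan11} extended it to matroids. Before~\cite{PT22}, it was improved in~\cite{BGPPS21} and through results for random order~\cite{ACK18,CSZ21}. For random order there is a $0.688$-approximation~\cite{CHLT25}, and no algorithm beats $0.7235$~\cite{GMS23}. For general matroids in random order, $1-1/e$ was exceeded only recently~\cite{EH26}.

Liu et al.~\cite{LPPSS21} approach $\beta$ when all elements are small, or when a number of elements depending on the accuracy is removed from the prophet. Theorem~\ref{thm:extra} is a resource augmentation result of a similar kind, with one extra element and no loss in the constant. Splitting elements into Poisson pieces was used for prophet inequalities by Harb~\cite{Harb25}. Scaling acceptance probabilities by the probability of being reached goes back at least to Alaei~\cite{Alaei14}.

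\section{Selectable Schemes Assuming Quotas of Small Load}\label{sec:quotas}

This section reduces the design of a scheme to the choice of quotas. It is the construction of~\cite{PT22}, adapted to thresholds that depend on the element. Throughout, $\Gamma\in(0,1)$ is fixed, time ranges over $[t_0,\infty)$, and $|df|$ is the Stieltjes measure of a monotone function $f$.

\subsection{From Quotas to Arrival Times}

Let $G_i(y):=\E(Y_i-y)^+$. This function is convex and nonincreasing, it satisfies $G_i(y)=\int_y^1\Pr[Y_i>s]\,ds$ on $[0,1]$, and $\sum_iG_i(0)=1$.

\begin{defn}
A \emph{quota} for $i$ is a continuous nondecreasing function $B_i$ with $B_i(t_0)=0$ and $B_i(\infty)=G_i(0)$. Given quotas for all the elements, define
\begin{gather*}
y_i(t):=\min\{y\ge0: G_i(y)\le B_i(t)\},\qquad S(t):=1-\Gamma\sum_jB_j(t),\\
b_i(t):=\exp\Big(-\Gamma\int_{t_0}^t\frac{dB_i}{S}\Big),\qquad U_i:=\frac{b_i}{S},\qquad \Load_i:=\Gamma\int U_i\,|dy_i| .
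\end{gather*}
\end{defn}

The function $G_i$ is strictly decreasing until it reaches zero. Hence $y_i$ falls continuously from $\operatorname{ess\,sup}Y_i$ to $0$, and $G_i(y_i(t))=B_i(t)$. Also $\prod_jb_j=S$, so $U_i=1/\prod_{j\ne i}b_j$ is nondecreasing.

\begin{lemma}\label{lem:scheme}
If $\Load_i\le1$ for all $i$, then there is a $\Gamma$-selectable scheme.
\end{lemma}
\begin{proof}
Each element $i$ independently draws an arrival time from the measure $\Gamma U_i|dy_i|$. With the remaining probability it is placed last and discarded. These measures have no atoms, so the times are almost surely distinct. We inspect the elements in order of arrival. An element $i$ arriving at time $t$ \emph{passes} if $Y_i>y_i(t)$, and we select the first element that passes.

Since $dB_i=\Pr[Y_i>y_i]\,|dy_i|$, the probability that $i$ arrives before $t$ and passes is
\[ \Gamma\int_{t_0}^tU_i\,dB_i=\int_{t_0}^tb_i\,\frac{\Gamma\,dB_i}{S}=1-b_i(t). \]
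By independence, an element $i$ arriving at $t$ is reached with probability $\prod_{j\ne i}b_j(t)=1/U_i(t)$, regardless of $v_i$. Therefore
\[ \Pr[\text{$i$ is selected}\mid v_i]=\Gamma\int\mathbf 1[Y_i>y_i(t)]\,|dy_i(t)|=\Gamma Y_i.\qedhere \]
\end{proof}

\subsection{Bounding the Load}

To bound a load we will only need an upper bound on the threshold.

\begin{claim}\label{clm:upper}
Suppose $\hat y$ falls continuously from $1$ to $0$ and satisfies $G_i(\hat y(t))\le B_i(t)$ for all $t$. Then $\int U|dy_i|\le\int U|d\hat y|$ for every bounded, continuous, nondecreasing $U\ge0$.
\end{claim}
\begin{proof}
The assumption gives $y_i\le\hat y$. Integrating by parts, $\int U|dy_i|=U(t_0)y_i(t_0)+\int y_i\,dU$, and the same identity holds for $\hat y$.
\end{proof}

\section{Quotas for Arbitrary Distributions}\label{sec:poisson}

In this section we construct the quotas and prove Theorems~\ref{thm:extra} and~\ref{thm:main}.

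\subsection{Notation}

Let $F:=\prod_iF_i$, and call $-\ln F(x)$ the \emph{level} of a value $x$. Thus high values have small levels. For a value $x$ of level $\lambda<\infty$, put $\Lambda_i(\lambda):=-\ln F_i(x)$, with $\Lambda_i(0)=0$. This does not depend on the choice of $x$. The functions $\Lambda_i$ are nondecreasing and $\sum_i\Lambda_i(\lambda)=\lambda$, so each of them is $1$-Lipschitz.

The level of $v_i$ is at least $s$ with probability $e^{-\Lambda_i(s)}$. At level $s<\infty$ we have $Y_i=e^{\Lambda_i(s)-s}$, and at level $\infty$ we have $Y_i=0$ almost surely. Hence
\begin{equation}\label{eq:G}
G_i(y)=\int_0^\infty\big(e^{-s}-ye^{-\Lambda_i(s)}\big)^+d\Lambda_i(s).
\end{equation}

The following functions of $\lambda\ge0$ depend on $\Gamma$ but not on the instance:
\begin{gather*}
S^0:=1-\Gamma+\Gamma(1+\lambda)e^{-\lambda},\qquad u:=1/S^0,\qquad \rho:=\Gamma e^{-\lambda}u,\qquad h:=\lambda\rho,\\
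\tau(\lambda):=\int_\lambda^\infty\rho,\qquad k:=h-\tau,\qquad T:=\tau(0).
\end{gather*}
Note that $u'=uh$. Substituting $y=e^{-\lambda}$ shows that $T$ is the left side of \eqref{eq:kertz}. Finally, let $\omega_i:=\rho\Lambda_i$, so that $\sum_i\omega_i=h$.

\subsection{Reducing to Poisson Quotas}

The \emph{Poisson quota} of $i$ uses the level as time:
\[ C_i(\lambda):=\int_0^\lambda e^{-s}\Lambda_i(s)\,ds=\int_0^\lambda\big(e^{-s}-e^{-\lambda}\big)\,d\Lambda_i(s). \]
By \eqref{eq:G} we have $C_i(\infty)=G_i(0)$, so this is a quota. Since $\sum_iC_i(\lambda)=1-(1+\lambda)e^{-\lambda}$, these quotas give $S=S^0$ on every instance. The corresponding functions $b_i$ and $U_i$ are
\[ b_i^0(\lambda)=\exp\Big(-\int_0^\lambda\omega_i\Big),\qquad U_i^0=u\,b_i^0,\qquad\text{with}\quad (U_i^0)'=U_i^0\,(h-\omega_i). \]
An infinitesimal element would use the threshold $e^{-\lambda}$ at time $\lambda$. The next lemma shows that a real element lags behind it by a factor of at most $1+\Lambda_i$.

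\begin{lemma}\label{lem:dom}
Let $\bar y_i(\lambda):=(1+\Lambda_i(\lambda))e^{-\lambda}$. Then $G_i(\bar y_i(\lambda))\le C_i(\lambda)$ for all $\lambda\ge0$.
\end{lemma}
\begin{proof}
Write $z=e^{-\lambda}$ and $\Lambda=\Lambda_i(\lambda)$. The function $e^{\Lambda_i(s)-s}$ is nonincreasing, so the integrand of \eqref{eq:G} is positive exactly on an initial interval, ending at some $s_0\le\infty$. With $\Lambda_0=\Lambda_i(s_0)$, we get
\[ G_i(\bar y_i(\lambda))=\int_0^{s_0}e^{-s}d\Lambda_i(s)-z(1+\Lambda)(1-e^{-\Lambda_0}). \]

First suppose $s_0\le\lambda$. Then the integral is at most $C_i(\lambda)+z\Lambda_0$. Since $(1+\Lambda_0)e^{-\Lambda_0}\le1$, we have
\[ \Lambda_0\le(1+\Lambda_0)(1-e^{-\Lambda_0})\le(1+\Lambda)(1-e^{-\Lambda_0}), \]
and the lemma follows.

Now suppose $s_0>\lambda$. For $s\ge\lambda$ the Lipschitz property gives $e^{-s}\le ze^{\Lambda-\Lambda_i(s)}$. So the integral is at most $C_i(\lambda)+z\Lambda+z(1-e^{\Lambda-\Lambda_0})$. This yields
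\[ G_i(\bar y_i(\lambda))\le C_i(\lambda)+ze^{-\Lambda_0}\big(1+\Lambda-e^{\Lambda}\big)\le C_i(\lambda).\qedhere \]
\end{proof}

The function $\bar y_i$ falls from $1$ to $0$. Since $0\le\Lambda_i'\le1$ and $0\le\Lambda_i\le\lambda$, its density satisfies
\begin{equation}\label{eq:dens}
0\le e^{-\lambda}(1-\Lambda_i')\le-\bar y_i'=e^{-\lambda}(1+\Lambda_i-\Lambda_i')\le1 .
\end{equation}

\begin{lemma}\label{lem:load}
For every $i$,
\[ \Gamma\int u\,|d\bar y_i|=T+\int_0^\infty\omega_ih
\qquad\text{and}\qquad
\Gamma\int U_i^0\,|d\bar y_i|=T+\int_0^\infty b_i^0\,\omega_i\,(k-\omega_i). \]
\end{lemma}
\begin{proof}
Write $\bar y_i=e^{-\lambda}+e^{-\lambda}\Lambda_i$. The second summand vanishes at $0$ and at $\infty$. Integrating it by parts, for $U\in\{u,U_i^0\}$ we get
\[ \Gamma\int U|d\bar y_i|=\int_0^\infty\Gamma e^{-\lambda}U+\int_0^\infty\Gamma e^{-\lambda}\Lambda_iU'. \]
For $U=u$ the two terms are $T$ and $\int\omega_ih$. For $U=U_i^0$ the first term is $\int\rho\,b_i^0=T-\int\tau\,\omega_ib_i^0$, and the second is $\int b_i^0\omega_i(h-\omega_i)$.
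\end{proof}

\subsection{One Extra Copy}

\begin{proof}[Proof of Theorem~\ref{thm:extra}]
Take $\Gamma=\beta$, so that $T=1$. Use the Poisson quotas, and let $y_i$ be their thresholds. Put $d_i:=\int\omega_ih$. Claim~\ref{clm:upper} and Lemmas~\ref{lem:dom} and~\ref{lem:load} give
\begin{equation}\label{eq:di}
\beta\int u\,|dy_i|\le1+d_i .
\end{equation}

We bound the sum of the $d_i$. We have $h^2=\beta\lambda e^{-\lambda}u'$ and $\beta\lambda e^{-\lambda}=1/u-(1-\beta)-\beta e^{-\lambda}$. Moreover, $u$ rises from $1$ to $1/(1-\beta)$, and $\beta\int e^{-\lambda}du=T-\beta$. Therefore
\begin{equation}\label{eq:sumd}
\sum_id_i=\int h^2=\ln\frac1{1-\beta}-\beta-(1-\beta)<0.37 .
\end{equation}

We hand a fraction $\kappa_i:=d_i/(1+d_i)$ of the quota of $i$ to the extra element, which we call $0$. Define
\[ \tilde b_i(t):=\exp\Big(-(1-\kappa_i)\int_0^t\omega_i\Big)\quad(i\in[n]),\qquad \tilde b_0(t):=\exp\Big(-\sum_i\kappa_i\int_0^t\omega_i\Big). \]
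The product of these $n+1$ functions is $S^0$.

Element $i\in[n]$ draws its arrival time from the measure $(1-\kappa_i)\beta u\tilde b_i|dy_i|$. Independently, element $0$ draws a pair $(i,t)$ from the measure $\kappa_i\beta u\tilde b_0|dy_i|$. It then becomes a copy of $i$ that arrives at time $t$ with threshold $y_i(t)$. By \eqref{eq:di} and \eqref{eq:sumd}, these measures have mass at most $1$ and less than $0.37$, respectively. An element that draws no time is not used.

As in the proof of Lemma~\ref{lem:scheme}, each $j\in\{0,\dots,n\}$ arrives and passes before $t$ with probability $1-\tilde b_j(t)$. Hence it is reached at time $t$ with probability $1/(u\tilde b_j)$. So element $i$ contributes $(1-\kappa_i)\beta\,\E[v_iY_i]$ to the expected value, and its copy contributes $\kappa_i\beta\,\E[v_iY_i]$. The total is $\beta\,\E[\max_iv_i]$. Optimality was shown in \S\ref{sec:results}.
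\end{proof}

\subsection{No Extra Copy}

From now on $\Gamma=0.74$ and $L:=1.2$. For negative arguments we set $u=S^0=U_i^0=\bar y_i=1$ and $C_i=\Lambda_i=0$.

We use a second timetable that runs ahead of the first until time $L$. It starts at $t_0=-0.4$, and at time $t$ it is at level $\phi(t):=t+(L-t)^+/4$. It therefore handles level $a\ge0$ at time $\sigma(a):=a-(L-a)^+/3$.

Since $k'=\rho\,(2-\lambda+\lambda h)$, the function $k$ is increasing on $[0,2]$. By Claim~\ref{clm:num}(i) below, it has a zero $\lambda^*\in(L,2)$. For $a\in[0,L]$ define
\begin{align*}
\gamma(a)&:=\Gamma e^{-a}\big(u(a)-u(\sigma(a))\big), & w(a)&:=\Gamma^2e^{-a}u(a)^2(L-a)/3,\\
\alpha(a)&:=\int_a^{\lambda^*}|k|\rho, & \psi(a)&:=\gamma(a)+\int_a^L(w+0.015\rho).
\end{align*}
None of these functions depends on the instance. All the numerical input to the proof is in the next claim; see \S\ref{sec:num}.

\begin{claim}\label{clm:num}
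For $\Gamma=0.74$:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $T\le0.989$, \ $k(L)\le-0.069$, and $k(2)>0$;
\item $\int_0^\infty(k^+)^2\le0.06$ and $\int_0^\infty k^+h\le0.111$;
\item $g:=\int_0^L\gamma$ lies in $[0.0144,\,0.015]$;
\item $w\le0.46\,|k|\rho$ and $\psi\le1.2\,\alpha$ on $[0,L]$.
\end{enumerate}
\end{claim}

We describe each element by two numbers:
\[ V_i:=\int_{\lambda^*}^\infty\omega_i(k-\omega_i)^+,\qquad A_i:=\int_0^{\lambda^*}|k|\,\omega_i=\int_0^{\lambda^*}\Big(\int_a^{\lambda^*}|k|\rho\Big)d\Lambda_i(a). \]
The function $b_i^0\le1$ is nonincreasing, and $k\le0$ before $\lambda^*$. So Lemma~\ref{lem:load} gives
\begin{equation}\label{eq:base}
\Gamma\int U_i^0|d\bar y_i|\le T+b_i^0(\lambda^*)(V_i-A_i)\le T+(V_i-A_i)^+ .
\end{equation}
Since $V_i\le\frac14\int(k^+)^2\le0.015$, every Poisson quota has load at most $1.004$. Dividing all arrival probabilities by $1.004$ only makes each element more likely to be reached, and so it already gives a $0.737$-selectable scheme.

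To do better, we move a fraction of each overloaded element to the second timetable. Let $D_i:=(V_i-0.008)^+\le0.007$. Set
\[ \theta_i:=\frac{D_i-A_i}{0.0144-1.2A_i}\quad\text{if }A_i<D_i,\qquad\theta_i:=0\quad\text{otherwise}. \]
Then $0\le\theta_i\le1$. Our final quotas, and the bounds on their thresholds, are
\[ B_i(t):=(1-\theta_i)\,C_i(t)+\theta_i\,C_i(\phi(t)),\qquad \hat y_i(t):=(1-\theta_i)\,\bar y_i(t)+\theta_i\,\bar y_i(\phi(t)). \]
Lemma~\ref{lem:dom} and the convexity of $G_i$ give $G_i(\hat y_i)\le B_i$. So by Claim~\ref{clm:upper},
\begin{equation}\label{eq:hat}
\Load_i\le\Gamma\int U_i\,|d\hat y_i| .
\end{equation}
The next three lemmas show that little is moved, that moving it reduces the load enough, and that the extra blocking is small.

\begin{lemma}\label{lem:few}
$\theta_iA_i\le0.0013$ for every $i$, and $\sum_i\theta_iA_i\le0.0051$.
\end{lemma}
\begin{proof}
Assume $\theta_i>0$. Put $p=0.0144$, $q=p-1.2D_i\ge0.006$, and $s=p-1.2A_i\in[q,p]$. By the AM--GM inequality,
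\[ \theta_iA_i=\frac{(p-s)(s-q)}{1.2^2\,s}\le\frac{(\sqrt p-\sqrt q)^2}{1.2^2}=\frac{D_i^2}{(\sqrt p+\sqrt q)^2}\le25.7\,D_i^2 . \]
Since $D_i\le0.007$, the first bound follows.

For the second bound, let $\bar\omega_i=\min(\omega_i,k^+)$ and $r_i=\int k^+\bar\omega_i$. By Cauchy--Schwarz and Claim~\ref{clm:num}(ii),
\[ V_i=r_i-\int\bar\omega_i^2\le r_i-r_i^2/0.06 . \]
The function $(r-r^2/0.06-0.008)/\sqrt r$ is maximized at $r=(1+\sqrt{2.6})/100$, where its square is less than $0.00175$. Hence $D_i^2\le0.00175\,r_i$. Finally $\sum_ir_i\le\int k^+h\le0.111$, and $25.7\cdot0.00175\cdot0.111<0.0051$.
\end{proof}

\begin{lemma}\label{lem:gain}
$\Gamma\int U_i^0\,|d\hat y_i|\le0.997$ for every $i$.
\end{lemma}
\begin{proof}
We drop the index $i$. The left side equals $\Gamma\int U^0|d\bar y|-\theta\,\mathcal G$, where
\[ \mathcal G:=\Gamma\int_0^L\big(U^0(a)-U^0(\sigma(a))\big)\,|d\bar y(a)| . \]
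We will show that $\mathcal G\ge0.0144-1.2A$. Then $\theta\mathcal G\ge(D-A)^+$, and by \eqref{eq:base} the left side is at most
\[ T+(V-A)^+-(D-A)^+\le0.989+0.008 . \]

On $[0,L]$ we have $(U^0)'=b^0u(h-\omega)\ge b^0(L)\,(u'-u\omega)\ge0$. Let
\[ \tilde\gamma(a):=\Gamma e^{-a}\int_{\sigma(a)^+}^au\,\omega . \]
Since $\omega\le h$, we have $\tilde\gamma\le\gamma$. Since $u\omega\le\Gamma u(a)^2\Lambda(a)$ on the interval of integration, we also have $\tilde\gamma\le\Lambda w$. Using \eqref{eq:dens},
\[ \mathcal G\ge b^0(L)\,\mathcal G',\qquad\text{where}\quad\mathcal G':=\int_0^L(1-\Lambda')(\gamma-\tilde\gamma)\in[0,g]. \]
Now $b^0(L)\ge1-\int_0^L\rho\Lambda$ and $g\le0.015$. Therefore
\[ \mathcal G\ge\mathcal G'-0.015\int_0^L\rho\Lambda\ge g-\int_0^L\gamma\Lambda'-\int_0^L(w+0.015\rho)\Lambda=g-\int_0^L\psi\,d\Lambda . \]
By Claim~\ref{clm:num}(iii) and (iv), this is at least $0.0144-1.2\int_0^L\alpha\,d\Lambda\ge0.0144-1.2A$.
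\end{proof}

\begin{lemma}\label{lem:harm}
$\Gamma\int U_i|d\hat y_i|\le e^{0.0003}\big(\Gamma\int U_i^0|d\hat y_i|+0.0026\big)$ for every $i$.
\end{lemma}
\begin{proof}
Recall that $U_i=b_i/S$. We compare $S$ with $S^0$, and then $b_i$ with $b_i^0$.

We have $S=S^0-\Gamma\Delta$, where
\[ \Delta(t):=\sum_j\theta_j\int_t^{\phi(t)}e^{-a}\Lambda_j(a)\,da\ge0 . \]
Only levels $a\le L$ contribute to $\Delta$, and at these levels $|k(a)|\ge0.069$. As $u$ is nondecreasing, Lemma~\ref{lem:few} gives
\[ \Gamma u\Delta\le\sum_j\theta_j\int_0^L\omega_j\le\frac{0.0051}{0.069}<0.074 . \]
Hence
\begin{equation}\label{eq:S}
S^0/S=1/(1-\Gamma u\Delta)\le1+1.08\,\Gamma u\Delta .
\end{equation}

Next, $1/S\ge u$, and the second timetable handles level $a$ at time $\sigma(a)$. So
\begin{align*}
-\ln b_i(t)&\ge(1-\theta_i)\,\Gamma\int_0^{t^+}u\,dC_i+\theta_i\,\Gamma\int_0^{\phi(t)}u(\sigma(a))\,dC_i(a)\\
&\ge\int_0^{t^+}\omega_i-\theta_i\int_0^L\gamma\Lambda_i .
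\end{align*}
For $0\le s\le a$ we have $u'(s)=\Gamma se^{-s}u(s)^2\le\Gamma u(a)^2/e$, and so $\gamma\le w/e$. By Claim~\ref{clm:num}(iv) and Lemma~\ref{lem:few},
\[ \theta_i\int_0^L\gamma\Lambda_i\le\frac{0.46}{e}\,\theta_iA_i<0.0003 . \]
Together with \eqref{eq:S} and $U_i^0\le u$, this gives
\[ U_i\le e^{0.0003}\big(U_i^0+1.08\,\Gamma u^2\Delta\big). \]

It remains to integrate the error term. By \eqref{eq:dens} and $\phi'\le1$, we have $|d\hat y_i|\le dt$. Level $a$ contributes to $\Delta(t)$ only for $t\in[\sigma(a),a]$, an interval of length $(L-a)/3$. Therefore
\[ 1.08\,\Gamma^2\int u^2\Delta\,|d\hat y_i|\le1.08\sum_j\theta_j\int_0^Lw\Lambda_j\le1.08\cdot0.46\cdot0.0051<0.0026 .\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:hat} and Lemmas~\ref{lem:gain} and~\ref{lem:harm}, every element satisfies
\[ \Load_i\le e^{0.0003}\,(0.997+0.0026)<1 . \]
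Lemma~\ref{lem:scheme} now gives a $0.74$-selectable scheme.
\end{proof}

\appendix
\section{Numerical Estimates}\label{sec:num}

Claim~\ref{clm:num} concerns the explicit function $u(\lambda)=1/\big(0.26+0.74(1+\lambda)e^{-\lambda}\big)$ and integrals of it. We evaluated the integrals by Simpson's rule, with steps between $0.1$ and $0.5$ for $\lambda\le6$. The tails are controlled by $\rho\le2.85e^{-\lambda}$ and $k^+\le h=\lambda\rho$.

\subsection{The Integrals over All Levels}

\begin{center}
\begin{tabular}{c|cccc}
$\lambda$ & $u$ & $\rho$ & $\tau$ & $k$\\\hline
0 & 1.0000 & 0.74000 & 0.98890 & $-0.9889$\\
0.5 & 1.0715 & 0.48094 & 0.69125 & $-0.4508$\\
1 & 1.2431 & 0.33840 & 0.48932 & $-0.1509$\\
1.2 & 1.3327 & 0.29704 & 0.42589 & $-0.0694$\\
1.5 & 1.4863 & 0.24542 & 0.34479 & 0.0233\\
2 & 1.7843 & 0.17869 & 0.23959 & 0.1178\\
2.5 & 2.1160 & 0.12853 & 0.16336 & 0.1580\\
3 & 2.4548 & 0.09044 & 0.10906 & 0.1623\\
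4 & 3.0509 & 0.04135 & 0.04578 & 0.1196\\
5 & 3.4493 & 0.01720 & 0.01806 & 0.0679\\
6 & 3.6652 & 0.00672 & 0.00687 & 0.0335\\
8 & 3.8134 & 0.00095 & 0.00095 & 0.0066
\end{tabular}
\end{center}
We obtain $T\approx0.9889$, $\lambda^*\approx1.414$, $\int(k^+)^2\approx0.0595$, and $\int k^+h\approx0.1098$. These values give parts (i) and (ii).

\subsection{The Functions on $[0,L]$}

\begin{center}
\begin{tabular}{c|ccccc}
$a$ & $\gamma$ & $w/(|k|\rho)$ & $\psi$ & $\alpha$ & $\psi/\alpha$\\\hline
0 & 0 & 0.299 & 0.1091 & 0.2803 & 0.39\\
0.15 & 0.00484 & 0.331 & 0.0836 & 0.1884 & 0.44\\
0.30 & 0.01541 & 0.364 & 0.0707 & 0.1248 & 0.57\\
0.45 & 0.02170 & 0.399 & 0.0589 & 0.0803 & 0.73\\
0.60 & 0.02089 & 0.431 & 0.0443 & 0.0496 & 0.89\\
0.75 & 0.01678 & 0.454 & 0.0300 & 0.0288 & 1.04\\
0.90 & 0.01132 & 0.448 & 0.0175 & 0.0151 & 1.16\\
0.95 & 0.00940 & 0.433 & 0.0138 & 0.0118 & 1.17\\
1.05 & 0.00554 & 0.363 & 0.0074 & 0.0067 & 1.11\\
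1.20 & 0 & 0 & 0 & 0.0020 & 0
\end{tabular}
\end{center}
Integrating $\gamma$ separately on the two sides of its kink at $a=0.3$ gives $g\approx0.0145$. The maximum of $w/(|k|\rho)$ is about $0.456$, near $a=0.81$. The maximum of $\psi/\alpha$ is about $1.17$, near $a=0.95$. These values give parts (iii) and (iv).

\end{document}
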